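# A modular Dehn invariant and the Haase–McAllister conjecture on period collapse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haase and McAllister conjectured in 2007 that every rational polytope with a polynomial Ehrhart function can be cut up and reassembled, by lattice-preserving maps, into integral simplices. We disprove this in every dimension $n\ge2$. In the plane we show that it holds for all polygons of denominator $N$ if and only if $N\le10$ or $N=12$, that is, if and only if the modular curve $X_1(N)$ has genus zero. We also classify polygons with polynomial Ehrhart function up to rational scissors congruence.

## 1. Introduction

Let $G_n=GL_n(\mathbb Z)\ltimes\mathbb Z^n$. Two subsets of $\mathbb R^n$ are *equidecomposable* if one has a finite partition into relatively open simplices whose images under suitable elements of $G_n$ partition the other. They are *rationally equidecomposable* if the simplices can be chosen rational.

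Polytopes are convex. The *denominator* of a rational point or polytope is the least positive dilation factor that makes it integral. A rational polytope $P$ is *pseudo-integral* if its Ehrhart function $L_P(t)=|tP\cap\mathbb Z^n|$, which in general is only a quasi-polynomial, is a polynomial.

**Conjecture** (Haase–McAllister [HM, Conjecture 3.2]). *Every pseudo-integral polytope is equidecomposable with a disjoint union of open integral simplices.*

### Previous results

McAllister and Woods [MW] showed that period collapse does not occur for $n=1$, and constructed pseudo-integral polygons of every denominator. Haase and McAllister verified the conjecture for those polygons and for a pyramid of Stanley. Kasprzyk and Wormleighton [KW] explained period collapse for duals of Fano polygons using mutations and Hilbert series. The conjecture is called a well-known open problem in [FPRR]. To my knowledge it was open for every $n\ge2$.

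A related question is whether equal Ehrhart functions imply equidecomposability. For *integral* polytopes the answer is yes, by Greenberg [Gr] for $n=2$, Erbe, Haase and Santos [EHS] for $n=3$, and Liu, Tang and Tao [LTT] for all $n$. Turner and Wu [TW1] found rational triangles with equal Ehrhart functions that are not rationally equidecomposable, but these triangles are not pseudo-integral. Their general criterion for polygons [TW2] involves infinitely many conditions.

### New results

**Theorem A.** *The triangle*
$$T=\operatorname{conv}\{(-\tfrac2{11},-\tfrac6{11}),\ (9,12),\ (-12,4)\}$$
*has $L_T(t)=95t^2+t+1$. For every $n\ge2$, the pseudo-integral polytope $T\times[0,1]^{n-2}$ is a counterexample to the conjecture.*

*More strongly, if this polytope is equidecomposable with a finite disjoint union of open rational simplices, then one of them has a vertex whose denominator is divisible by $11$. This holds even if irrational cuts are allowed and lower-dimensional pieces are ignored.*

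Put $\mathcal N=\{1,2,\dots,10,12\}$.

**Theorem B.**

1. *The conjecture holds for every pseudo-integral polygon in $\mathbb R^2$ all of whose vertices have denominators in $\mathcal N$.*
2. *For each $N\notin\mathcal N$ there is a pseudo-integral triangle, with two integral vertices and one vertex of denominator $N$, for which the second paragraph of Theorem A holds with $N$ in place of $11$.*

In Section 2 we define groups $M_N$ and invariants $\Delta_N(P)\in M_N$. Each $\Delta_N(P)$ is a sum over the vertices of $P$ of denominator $N$, so only finitely many can be nonzero.

**Theorem C.** *Two pseudo-integral polygons $P,Q\subset\mathbb R^2$ are rationally equidecomposable if and only if $L_P=L_Q$ and $\Delta_N(P)=\Delta_N(Q)$ for all $N\ge2$. The polygon $P$ is rationally equidecomposable with a disjoint union of open integral simplices if and only if $\Delta_N(P)=0$ for all $N\ge2$.*

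### Method

Ring and Schürmann [RS] obtain local formulas for Ehrhart coefficients by tiling a neighbourhood of a polytope with bounded regions that depend only on its local cones, and then measuring the tiles. We use this idea, but record the scissors class of each tile instead of its volume. Modulo integral polygons, only the corner tiles survive. Their classes define a homomorphism on a central extension of $\Gamma_1(N)$. Shears around the cusps can cancel the periodic part of any such class's Ehrhart function, while the homology of $X_1(N)$ remains as an obstruction.

The symbols we use are Manin's [Ma]. Closely related symbols serve as birational invariants in [KPT]. The cancellation argument in Section 6 follows [LTT].

## 2. The invariants

### 2.1 Modular symbols

Write $G=G_2$, and let $G^+$ be its orientation-preserving subgroup. A *lattice line* is a line through two lattice points.

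Every rational line $\ell$ can be moved by $G^+$ to $\{y=\beta\}$, with $\beta=b/m\in(0,1]$ in lowest terms. We call $\beta$ the *height* of $\ell$. It is $1$ for lattice lines, and otherwise is unique up to $\beta\leftrightarrow1-\beta$. In these coordinates the pointwise stabilizer of $\ell$ in $G^+$ is generated by the shear
$$s_\ell(x,y)=(x+b-my,\ y).$$
This is the generator that turns rays issuing from $\ell$ counterclockwise.

Let $N\ge2$. The group $G^+$ is transitive on points of denominator $N$. Let $\Gamma_N\subset G^+$ be the stabilizer of $v_N=(1/N,0)$. Taking linear parts identifies $\Gamma_N$ with $\Gamma_1(N)$. The stabilizer of $v_N$ in $G$ is generated by $\Gamma_N$ and $\iota(x,y)=(x,-y)$. We use three classical facts (see [DS] for background).

* **(F1)** For $N\le4$, the group $\Gamma_N$ is generated by the shears with linear parts $\left(\begin{smallmatrix}1&-1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\N&1\end{smallmatrix}\right)$.
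* **(F2)** For $N\ge5$, it is the fundamental group of $X_1(N)$ minus its cusps. The cusps are the $\Gamma_N$-orbits of rational lines $\ell\ni v_N$. The stabilizer of $\ell$ is generated by $s_\ell$, and the $s_\ell$ are consistently oriented loops around the cusps.
* **(F3)** The genus $g_N$ of $X_1(N)$ is zero exactly for $N\in\mathcal N$.

Put $H_N=\Gamma_N^{\rm ab}/\langle s_\ell:\ell\ni v_N\rangle$. Then $H_N=0$ for $N\in\mathcal N$, and $H_N=H_1(X_1(N),\mathbb Z)$ for $N\ge5$.

Let $S_N$ be the abelian group generated by symbols $\{\ell,\ell'\}$, for rational lines through $v_N$, subject to
$$\{\ell,\ell'\}+\{\ell',\ell''\}=\{\ell,\ell''\},\qquad \{\gamma\ell,\gamma\ell'\}=\{\ell,\ell'\}\quad(\gamma\in\Gamma_N).$$
Define $M_N=S_N/(1+\iota)S_N$, so that reflections change the sign of a symbol in $M_N$. The rule $d(\gamma)=\{\ell,\gamma\ell\}$ is independent of $\ell$ and defines a homomorphism $d:H_N\to M_N$.

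**Lemma 1.** *For $N\ge5$, the kernel of $d$ is $(1+\iota)H_N$, and the image of $d$ has rank $g_N$.*

*Proof.* Take $\Gamma_N$-homology of the augmentation sequence of $\mathbb Z[\mathbb P^1(\mathbb Q)]$. By Shapiro's lemma and (F2), we get an $\iota$-equivariant exact sequence
$$0\to H_N\to S_N\xrightarrow{\partial}\mathbb Z[\text{cusps}]\xrightarrow{\deg}\mathbb Z\to0.$$
Suppose $(1+\iota)y\in H_N$. Then $(1+\iota)\partial y=0$. Since $\iota$ permutes the cusps, $\partial y=(1-\iota)x$ for some $x$. The cusp of the horizontal line is fixed by $\iota$, so we may assume $\deg x=0$ and write $x=\partial y'$. Then $y_0=y-(1-\iota)y'$ lies in $H_N$, and $(1+\iota)y=(1+\iota)y_0$. This identifies the kernel.

The involution $\iota$ reverses the orientation of $X_1(N)$. Its two eigenspaces on rational homology are therefore isotropic for the intersection form, and each has dimension $g_N$. ∎

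### 2.2 Rational polygons

Let $\mathcal F$ be the $\mathbb Z$-span of the indicator functions of rational polytopes in $\mathbb R^2$. Let $v$ have denominator $N$. For $f\in\mathcal F$ and a ray $r$ from $v$, let $f(r)$, $f(r^+)$ and $f(r^-)$ be the values of $f$ near $v$ on $r$, just counterclockwise of $r$, and just clockwise of $r$. Put
$$\delta_v(f)=\sum_r\bigl(f(r^+)-f(r^-)\bigr)\{r,r_0\}\in M_N,\qquad \Delta_N(f)=\sum_{v\text{ of denominator }N}\delta_v(f).$$
Here a ray stands for its line, moved to $v_N$ by $G^+$. The jumps around $v$ sum to zero, so the choice of the rational ray $r_0$ is irrelevant. Both sums are finite.

The map $\Delta_N$ is additive. It is $G$-invariant, because a reflection changes the signs of both jumps and symbols. A corner running counterclockwise from $r$ to $r'$ contributes $\{r,r'\}$, and points of a polygon that are not vertices contribute nothing. In particular, $\Delta_N$ vanishes on open integral simplices.

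### 2.3 Irrational cuts and higher dimensions

**Proposition 2.** *Let $N,n\ge2$, and let $\phi:M_N\to\mathbb R$ be a homomorphism. There is a $G_n$-invariant real function $D$ on all full-dimensional polytopes in $\mathbb R^n$, rational or not, such that:*

1. *If $\sum m_i1_{P_i}=0$ almost everywhere, then $\sum m_iD(P_i)=0$.*
2. *$D(P)=0$ if $P$ is rational and no vertex has denominator divisible by $N$.*
3. *$D(T'\times[0,1]^{n-2})=\phi(\Delta_N(T'))$ for every triangle $T'$ with two integral vertices and one vertex of denominator $N$.*

*Proof.* **A planar functional.** Let $\rho$ be a compactly supported function on $\mathbb R^2$ that is polynomial on each open cell of a finite line arrangement. For a ray $r$ from $v_N$, let $j_r$ be the jump of $\rho$ across $r$, counterclockwise side minus clockwise side. It is a piecewise polynomial function on $r$, and is zero for all but finitely many $r$. Write $j_r(0)$ for its limit at $v_N$. Then $\sum_rj_r(0)=0$.

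The function $c(\gamma)=\phi\{\gamma r_0,r_0\}$ is a homomorphism on $\Gamma_N$. We construct linear functionals $\Psi_r$ on jump functions such that
$$\Psi_{\gamma r}(j\circ\gamma^{-1})=\Psi_r(j)+c(\gamma)j(0)\qquad(\gamma\in\Gamma_N).\tag{1}$$
For rational $r$, take $\Psi_r(j)=j(0)\,\phi\{r,r_0\}$.

Now choose one ray $r=v_N+\mathbb R_{>0}u$ in each orbit of irrational rays. An element $\gamma$ of its stabilizer multiplies $u$ by some $m(\gamma)>0$. The homomorphism $m$ is injective because $u$ has irrational slope. Its image is discrete because $m+m^{-1}\in\mathbb Z$. So the stabilizer is cyclic, and on it $c=k\log m$ for some real $k$. Define
$$\Psi_r(j)=k\lim_{\eta\to0^+}\left(\int_\eta^\infty j(v_N+su)\frac{ds}{s}+j(0)\log\eta\right).$$
A change of variable proves (1) for the stabilizer. Formula (1) then defines $\Psi$ consistently on the whole orbit.

Since $\sum_r j_r(0)=0$, the linear functional $E(\rho)=\sum_r\Psi_r(j_r)$ is $\Gamma_N$-invariant. Its symmetrization $E'(\rho)=\frac12(E(\rho)+E(\rho\circ\iota))$ is also $\iota$-invariant. If all rays with $j_r\ne0$ are rational, then
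$$E'(\rho)=\sum_rj_r(0)\,\phi\{r,r_0\}.\tag{2}$$

**Summing over flats.** Put $A_0=\{v_N\}\times\mathbb R^{n-2}$ and
$$\rho_P(y)=\operatorname{vol}_{n-2}\{z:(y,z)\in P\}.$$
For $n=2$ this means $\rho_P=1_P$. The stabilizer of $A_0$ in $G_n$ acts on $y$ through the stabilizer of $v_N$, and it preserves fibre volumes. So for $A=gA_0$ the number $D_A(P)=E'(\rho_{g^{-1}P})$ is well defined. Set
$$D(P)=\sum_{A\in G_nA_0}D_A(P).$$

We check that the sum is finite. By dominated convergence, $\rho_P$ is continuous at $y$ unless the fibre over $y$ meets $\partial P$ in positive $(n-2)$-dimensional measure. Hence $j_r\neq0$ only if $r\times\mathbb R^{n-2}$ lies in a facet hyperplane. So $D_A(P)=0$ if $A$ lies in no facet hyperplane. The same holds by (2) if $A$ lies in exactly one and that hyperplane is rational, because opposite rays have the same symbol. In all other cases, $A$ is the intersection of two facet hyperplanes or lies in an irrational one. An irrational hyperplane contains at most one rational flat of codimension two, so only finitely many $A$ contribute.

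Invariance and property 1 now follow from the construction.

Suppose $P$ is rational and $D_A(P)\ne0$. Then $A$ is the intersection of two facet hyperplanes, and by (2) it meets $P$. Thus $A$ contains a vertex of $P$. Every rational point of $A$ has denominator divisible by $N$, which proves property 2.

For property 3, move the nonintegral vertex to $v_N$. Every nonempty intersection of two facet hyperplanes other than $A_0$ contains a lattice point. So only $A_0$ contributes, and (2) gives the result. ∎

## 3. A local formula by corner tiles

Let $\mathcal K=\mathcal F/\langle f-f\circ g:g\in G\rangle$ be the scissors congruence group. Let $\mathcal F_{\mathbb Z}\subset\mathcal F$ be the span of the integral polytopes, and let $\overline{\mathcal K}$ be the quotient of $\mathcal K$ by the image of $\mathcal F_{\mathbb Z}$. The Ehrhart function $L_f(t)=\sum_{x\in\mathbb Z^2}f(x/t)$ is defined on $\mathcal K$. It induces a map $\overline L$ from $\overline{\mathcal K}$ to quasi-polynomials modulo polynomials.

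Let $\mathcal F'\subset\mathcal F$ be spanned by the rational points, segments and polygons all of whose edges lie on lattice lines. For a nonintegral rational point $v$, let $\mathcal C_v$ be the group of germs at $v$ of elements of $\mathcal F'$. Call a germ *flat* if it is an integer combination of the whole plane and of closed half-planes bounded by lattice lines through $v$.

**Lemma 3.** *If $f\in\mathcal F'$ is flat at every nonintegral rational point, then $f\in\mathcal F_{\mathbb Z}$.*

*Proof.* Along a lattice line, consider the differences between the value of $f$ on the line and its values on the two sides. These are step functions. By flatness, their steps occur only at lattice points.

Hence the oriented boundary of $f$, viewed as a 2-chain, is a cycle of integral segments. Coning it from the origin gives a combination of integral triangles with the same boundary. After subtracting this combination, we may assume $f=0$ almost everywhere. Then, off a finite set, $f$ is supported on finitely many lattice lines and is constant on each of their primitive segments. After subtracting integral segments, $f$ has finite support.

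Finally, a flat germ that vanishes off $v$ also vanishes at $v$. To see this, write it as $\sum_\ell f_\ell$, where $f_\ell$ is constant on $\ell$ and on each side of $\ell$. The differences along $\ell$ vanish, so each $f_\ell$ is constant. Thus $f$ is supported on $\mathbb Z^2$. ∎

A *lattice ray* from $v$ is a ray $r$ contained in a lattice line. Let $a(r)$ be its first lattice point. We assign *tiles* to closed pointed cones at $v$:

* the apex has tile $\{v\}$;
* a lattice ray $r$ has tile $[v,a(r)]$;
* the cone between lattice rays $r,r'$ has tile $\operatorname{conv}\{v,a(r),a(r')\}$.

A tile lies in $\mathcal F'$, has the same germ at $v$ as its cone, and is flat at all other nonintegral rational points. The directions of lattice rays are dense, so these cones span $\mathcal C_v$.

By Lemma 3, taking the class of the tile extends to a homomorphism $\kappa:\mathcal C_v\to\overline{\mathcal K}$. It kills flat germs and is $G$-invariant. Subtracting from $f$ the tiles for its finitely many nonflat germs $f_v$, Lemma 3 also gives the **local formula**
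$$[f]=\sum_v\kappa(f_v)\quad\text{in }\overline{\mathcal K},\qquad f\in\mathcal F'.\tag{3}$$

Let $v$ have denominator $N$, and put $\Lambda_v=\mathbb Z^2+\mathbb Zv$. Let $\chi:\Lambda_v\to\mathbb Z/N$ be the homomorphism with kernel $\mathbb Z^2$ and $\chi(-v)=1$. The next lemma is a standard kind of Fourier–Dedekind computation (compare [BR]).

**Lemma 4.** *Let a tile have vertices $v,v+b_1,\dots,v+b_k$, and put $\Pi=\Lambda_v\cap\{\sum y_ib_i:0\le y_i<1\}$. Modulo polynomials, its Ehrhart function is*
$$\frac1N\sum_{\zeta^N=1,\ \zeta\ne1}\sigma(\zeta)\zeta^{-t},\qquad \sigma(\zeta)=\frac{\sum_{y\in\Pi}\zeta^{\chi(y)}}{(1-\zeta)^k}.$$
*If the cone is generated by part $u_1,\dots,u_k$ of a basis of $\Lambda_v$, then $\sigma(\zeta)=\prod_i(1-\zeta^{\chi(u_i)})^{-1}$.*

*Proof.* The point $tv+x$ is integral exactly when $x\in\Lambda_v$ and $\chi(x)=t$. So the Ehrhart function is $\frac1N\sum_{\zeta^N=1}\zeta^{-t}Z_\zeta(t)$, where $Z_\zeta(t)$ is the sum of $\zeta^{\chi(x)}$ over $\Lambda_v\cap t\operatorname{conv}\{0,b_1,\dots,b_k\}$. Since $\chi(b_i)=1$,
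$$\sum_{t\ge0}Z_\zeta(t)z^t=\frac{\sum_{y\in\Pi}\zeta^{\chi(y)}z^{\lceil\sum y_i\rceil}}{(1-z)(1-\zeta z)^k}.$$
This is a proper rational function. Hence $Z_1$ is a polynomial, and for $\zeta\ne1$ partial fractions give $Z_\zeta(t)=\sigma(\zeta)+\zeta^t\cdot(\text{polynomial})$. For the last assertion, write $b_i=m_iu_i$ and sum the geometric series. ∎

Thus, for $c\in\mathcal C_v$, the class $\overline L\kappa(c)$ has a unique periodic representative $F_c$ of mean zero. It has period dividing $N$, and it is rational-valued by Galois invariance.

## 4. Proof of Theorem A

For $v=(-2/11,-6/11)$ we have
$$\Lambda_v=\{(a,b)/11:\ a,b\in\mathbb Z,\ b\equiv3a \bmod 11\},\qquad\chi\bigl((a,b)/11\bigr)=6a.$$
Consider the following vectors of $\Lambda_v$.

| $j$ | 0 | 1 | 2 | 3 | 4 | 5 |
|---|---|---|---|---|---|---|
| $11u_j$ | $(101,138)$ | $(27,37)$ | $(7,10)$ | $(1,3)$ | $(-3,2)$ | $(-13,5)$ |
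| $p_j=\chi(u_j)$ | 1 | 8 | 9 | 6 | 4 | 10 |

We have $p_j\equiv(-3)^j$ and $\det(u_j,u_{j+1})=1/11$. So consecutive vectors form positively oriented bases of $\Lambda_v$, and each $u_j$ spans a lattice ray. The other vertices of $T$ are $v+u_0$ and $v+10u_5$. Hence the $u_j$ divide the corner of $T$ at $v$ into five cones.

**The Ehrhart function is a polynomial.** By (3) and Lemma 4, it suffices to show that
$$\sigma=\sum_{j=0}^4\frac1{(1-\zeta^{p_j})(1-\zeta^{p_{j+1}})}-\sum_{j=1}^4\frac1{1-\zeta^{p_j}}$$
vanishes for $\zeta=e^{2\pi ik/11}\neq1$. Put $c_j=\cot(\pi kp_j/11)$, so that $(1-\zeta^{p_j})^{-1}=(1+ic_j)/2$. Then
$$\sigma=-\frac34+\frac i4(c_0+c_5)-\frac14\sum_{j=0}^4c_jc_{j+1}.$$
Here $c_5=-c_0$. The residues $kp_0,\dots,kp_4$ represent $(\mathbb Z/11)^\times/\{\pm1\}$. The cotangent formula for Dedekind sums [BR] therefore gives
$$\sum_{j=0}^4c_jc_{j+1}=-\frac12\sum_{a=1}^{10}\cot\frac{\pi a}{11}\cot\frac{3\pi a}{11}=-22\,s(3,11).$$
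From the sawtooth definition, $s(3,11)=\frac2{484}(45-7-35+27+3)=\frac3{22}$. Hence $\sigma=0$.

The triangle has area $95$ and lattice perimeter $1+\frac1{11}+\frac{10}{11}=2$. Pick's formula at multiples of $11$ now gives $L_T(t)=95t^2+t+1$. The Ehrhart function of $T\times[0,1]^{n-2}$ is $(t+1)^{n-2}L_T(t)$.

**The invariant is nonzero.** Define $\lambda:\mathbb P^1(\mathbb F_{11})\to\mathbb Z$ by
$$\lambda(3)=\lambda(4)=1,\qquad\lambda(7)=\lambda(8)=-1,\qquad\lambda=0\text{ elsewhere}.$$
Then
$$\lambda(-x)=-\lambda(x),\qquad\lambda(1/x)=\lambda(x),\qquad\lambda(x)=\lambda(1+x)+\lambda(1+1/x).\tag{4}$$
By symmetry, the last identity needs checking only at $x=0,1,2,3,5,7,10$, where it is immediate.

For a positively oriented basis $(u,u')$ of $\Lambda_v$, put
$$\phi\{v+\mathbb Ru,\ v+\mathbb Ru'\}=\lambda\bigl(\chi(u')/\chi(u)\bigr).$$
This assigns a number to each oriented edge of the Farey triangulation of $\Lambda_v$. Reversing the edge replaces $(u,u')$ by $(u',-u)$, which changes the sign. The last identity in (4) gives additivity on the triangle $u,u+u',u'$. The Farey complex is connected and simply connected, so $\phi$ extends uniquely to an additive function of all pairs of rational lines through $v$.

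The stabilizer of $v$ preserves $\Lambda_v$ and $\chi$. Its orientation-preserving elements therefore preserve $\phi$, and the others change its sign, by the first identity in (4). Thus $\phi$ is a homomorphism $M_{11}\to\mathbb Z$, and
$$\phi(\Delta_{11}(T))=5\lambda(-3)=-5.$$

Proposition 2 gives $D(T\times[0,1]^{n-2})=-5$. Equidecompositions preserve the sum of $D$ over the full-dimensional pieces. By property 2, this sum is zero for a union of rational simplices having no vertex of denominator divisible by $11$. ∎

**Remark.** Replace the vertex $(9,12)$ by $(110,150)=v+12u_0$. The corner at $v$ is unchanged, and the Ehrhart polynomial becomes $1140t^2+2t+1$. This is also the Ehrhart polynomial of the integral parallelogram spanned by $(1,0)$ and $(1,1140)$. So the theorem of [LTT] fails if just one of the two polytopes is allowed to be pseudo-integral.

## 5. Corner tiles and $\Gamma_1(N)$

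Let $B_2(x)=\{x\}^2-\{x\}+\frac16$. Let $B_1(x)=\{x\}-\frac12$ for $x\notin\mathbb Z$, and $B_1(x)=0$ for $x\in\mathbb Z$. With $\mu$ the Möbius function,
$$\sum_{j\ge1}\frac{\mu(j)}jB_1(jx)=-\frac{\sin2\pi x}\pi,\qquad\sum_{j\ge1}\frac{\mu(j)}{j^2}B_2(jx)=\frac{\cos2\pi x}{\pi^2}.\tag{5}$$
The first identity is Davenport's [Da]. The second is Möbius inversion of an absolutely convergent Fourier series. It shows that the functions $t\mapsto B_2(t\beta)$ on $\mathbb Z$, for rational $\beta\in[0,\frac12]$, are linearly independent.

### 5.1 Sectors and shears

Fix $N\ge2$, and describe lattice rays from $v_N$ by real angles. For such angles $\theta\le\theta'$, let $\langle\theta,\theta'\rangle$ be the germ of the half-open sector $[\theta,\theta')$ without its apex, counted with multiplicity if it winds. Put $\langle\theta',\theta\rangle=-\langle\theta,\theta'\rangle$. If $r,r'$ are the open rays with angles $\theta,\theta'$, then
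$$\iota\langle\theta,\theta'\rangle=\langle-\theta',-\theta\rangle+\iota r-\iota r'.\tag{6}$$

Let $\widetilde\Gamma_N$ be the group of all lifts to $\mathbb R$ of the action of $\Gamma_N$ on the circle of rays. It is a central extension of $\Gamma_N$ by the group generated by $z:\theta\mapsto\theta+2\pi$. Define
$$h(\gamma)=\kappa\langle\theta,\gamma\theta\rangle\in\overline{\mathcal K}.$$
Additivity and invariance of $\kappa$ show that $h$ is independent of $\theta$ and is a homomorphism. The whole plane is flat, so $h(z)=-\mathrm{pt}_N$, where $\mathrm{pt}_N$ is the class of a point of denominator $N$. Also $\delta_{v_N}\langle\theta,\gamma\theta\rangle=d(\gamma)$.

Let $\tilde s_\ell$ be the lift of $s_\ell$ that fixes the directions of $\ell$.

**Lemma 5.** *If $\ell\ni v_N$ has height $\beta=b/m$, then $h(\tilde s_\ell)$ equals the class $\varepsilon(\beta)$ of*
$$U_0=\{0\le y<\beta,\ 0\le x<b-my\}.$$
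*Moreover, $\varepsilon(1)=0$, $\varepsilon(\beta)=\varepsilon(1-\beta)$ for $\beta<1$, and $\overline L\varepsilon(\beta)=-\frac m2B_2(t\beta)$.*

*Proof.* Use coordinates in which $\ell=\{y=\beta\}$, and write the apex as $(k\beta,\beta)$. Take $\theta$ pointing to the origin. By (3), $h(\tilde s_\ell)$ is the class of
$$U=\{0\le y<\beta,\ ky\le x<ky+b-my\}.$$
The function $q=1_{0\le y<\beta}\,(1_{x\ge ky}-1_{x\ge0})$ lies in $\mathcal F$, and $1_U-1_{U_0}=q-q\circ s_\ell^{-1}$. So $[U]=[U_0]$.

For $\beta=1$ we have $1_{U_0}\in\mathcal F_{\mathbb Z}$. For $\beta<1$, the same line also has height $1-\beta$. Finally, counting by rows gives
$$L_{U_0}(t)=\tfrac m2\bigl(t^2\beta^2+t\beta+\{t\beta\}-\{t\beta\}^2\bigr).\qquad∎$$

Let $\mathcal E\subset\overline{\mathcal K}$ be generated by all $\varepsilon(\beta)$ and all $\mathrm{pt}_N$.

**Lemma 6.** *$\overline L$ is injective on $\mathcal E$.*

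*Proof.* The generators of *level* $N\ge2$ are $\mathrm{pt}_N$ and the $\varepsilon(\beta)$ with $\beta\in(0,\frac12]$ of denominator $N$. We claim that one generator of level $N$ is an integer combination of the other generators of level at most $N$.

Let $N\ge5$. By (F2), the product of the $s_\ell$ over representatives of the cusps lies in the commutator subgroup. Hence $\sum_\ell h(\tilde s_\ell)\in\mathbb Z\,\mathrm{pt}_N$. All heights in this sum have denominators dividing $N$. Exactly one cusp has height $1/N$, because every such pair of a point and a line is $G^+$-equivalent to $\bigl((0,1/N),\{y=1/N\}\bigr)$. So $\varepsilon(1/N)$ is redundant.

Let $N\le4$. Let $\omega$ be the product of the lifted shears in (F1), in the order listed. Its matrix has trace $2-N$. It sends $\pi/2$ to $3\pi/4$ and commutes with translation by $\pi$, so its translation number lies in $[0,\pi]$. For $N=2,3,4$ that number is therefore $\pi/2$, $2\pi/3$, $\pi$ respectively. This gives
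$$\omega^4=z,\qquad\omega^3=z,\qquad\omega^2=z\tilde s_\ell^{\,j}\ \text{ for some }\ell,j,$$
respectively. In each case $\mathrm{pt}_N$ is redundant. The claim follows.

Let $e_M$ be the number of $\beta\in(0,\frac12]$ of denominator at most $M$. By the claim, the subgroup generated in levels at most $M$ can be generated by $e_M$ elements. By Lemma 5 and (5), its image under $\overline L$ has rank at least $e_M$. So $\overline L$ is injective on it, for every $M$. ∎

**Lemma 7.** *Let $\gamma\in\widetilde\Gamma_N$. If $N\in\mathcal N$ or $d(\gamma)=0$, then $h(\gamma)\in\mathcal E$.*

*Proof.* Modulo $\mathcal E$, the map $h$ factors through $H_N$, which is zero for $N\in\mathcal N$. Otherwise, by Lemma 1, it suffices to show that $h(\gamma_0)+h(\iota\gamma_0\iota)=0$ for all $\gamma_0$. Apply $\kappa$ to (6) with $\theta'=\gamma_0\theta$. The two rays are $G$-equivalent, so their classes cancel, and the identity follows. ∎

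### 5.2 The odd part of the Ehrhart function

The *type* $\alpha\in(0,1)$ of a lattice ray $r$ from $v$ is the lattice length of $[v,a(r)]$. Such a ray is $G^+$-equivalent to $(-\alpha,0)+\mathbb R_{>0}e_1$. Consequently, types classify lattice rays under both $G^+$ and $G$, and the types occurring at $v_N$ are all fractions in $(0,1)$ of denominator $N$. The opposite ray has type $1-\alpha$.

For a germ $c$, put
$$w_\alpha(c)=\sum_{r\text{ of type }\alpha}\bigl(2c(r)-c(r^+)-c(r^-)\bigr).$$
A ray has weight $2$ at its type. A sector $\langle\theta,\theta'\rangle$ has weight $+1$ at its initial type and $-1$ at its terminal type.

**Lemma 8.** $F_c(t)-F_c(-t)=-\sum_\alpha w_\alpha(c)B_1(t\alpha)$.

*Proof.* Both sides are odd and periodic in $t$, and additive in $c$. So it suffices to compare them modulo polynomials for tiles. For a point, both vanish. A segment of type $\alpha$ has Ehrhart function $\lfloor t\alpha\rfloor+1$, which gives $-2B_1(t\alpha)$.

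For a triangle with types $\alpha,\alpha'$, Ehrhart–Macdonald reciprocity says that $L(t)-L(-t)$ counts boundary points. Modulo polynomials, this count is
$$\lfloor t\alpha\rfloor+\lfloor t\alpha'\rfloor-1_{N\mid t}\equiv-B_1(t\alpha)-B_1(t\alpha').\qquad∎$$

### 5.3 Proof of Theorem B(2)

Let $N\notin\mathcal N$. By Lemma 1, there are $\gamma_0\in\widetilde\Gamma_N$ and $\phi:M_N\to\mathbb R$ with $\phi(d(\gamma_0))\ne0$. By Lemmas 4 and 8, $\overline Lh(\gamma_0)$ is represented by an even, rational-valued function on $\mathbb Z/N$.

The functions $B_2(tj/N)$, for $0\le j\le N/2$, are independent and hence form a basis of such functions. For $1\le j\le N/2$, the line $\ell_j$ through $v_N$ with direction $(1,j)$ has height $j/N$. By Lemma 5, there are integers $k\ge1$ and $k_j$ such that $\gamma_1=\gamma_0^k\prod_j\tilde s_{\ell_j}^{\,k_j}$ satisfies
$$\overline Lh(\gamma_1)=0,\qquad\phi(d(\gamma_1))\ne0.$$

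Let $\Sigma$ be generated by the $\tilde s_\ell$ for lattice lines $\ell\ni v_N$. Both $h$ and $d$ vanish on $\Sigma$. Every $\Sigma$-orbit in $\mathbb R$ is dense. Indeed, suppose $\theta$ is a direction of a lattice line $\ell$ and $|\varphi-\theta|<\pi$. Then positive or negative powers of $\tilde s_\ell$ make $\varphi$ converge to $\theta$. So an orbit closure containing $\varphi$ contains $[\varphi-\pi,\varphi+\pi]$, and is therefore all of $\mathbb R$.

Fix the angle $\theta$ of a lattice ray, and choose $\gamma\in\Sigma\gamma_1$ with $\theta<\gamma\theta<\theta+\pi$. Let $T_N$ be the tile of the closed cone from $\gamma\theta$ to $\theta+\pi$. This cone and $\langle\theta,\gamma\theta\rangle$ add up to a closed half-plane. Hence
$$[T_N]=-h(\gamma_1),\qquad\Delta_N(T_N)=-d(\gamma_1).$$
So $T_N$ is pseudo-integral and $\phi(\Delta_N(T_N))\neq0$. Proposition 2 finishes the proof as in Section 4. ∎

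## 6. Completeness of the invariants

**Proposition 9.** *Let $f\in\mathcal F'$. If $L_f$ is a polynomial and $\Delta_N(f)=0$ for all $N\notin\mathcal N$, then $[f]=0$ in $\overline{\mathcal K}$.*

*Proof.* Move the nonflat germs of $f$ at points of denominator $N$ to $v_N$ by $G^+$, and let $c_N$ be their sum. Then $[f]=\sum_N\kappa(c_N)$ and $\delta_{v_N}(c_N)=\Delta_N(f)$. We simplify $c_N$ without changing its images under $\kappa$ and $\delta_{v_N}$.

Since $L_f$ is a polynomial, $\sum_NF_{c_N}=0$. Lemma 8 and (5) give
$$\sum_N\sum_\alpha w_\alpha(c_N)\sin2\pi t\alpha=0\qquad(t\in\mathbb Z).$$
Each type belongs to just one $N$, so $w_\alpha(c_N)=w_{1-\alpha}(c_N)$. Also, $w_{1/2}(c_2)$ is even, being congruent modulo $2$ to the sum of the jumps of $c_2$. A closed half-plane has weight $1$ at each of its two opposite boundary rays. By adding flat germs, we may therefore assume that all $w_\alpha(c_N)$ vanish.

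Write $c_N$ as a sum of sectors, a combination $\sum n_rr$ of open rays, and a multiple of the apex. The total weight is $2\sum n_r$, so $\sum n_r=0$. The germ $\iota\langle\theta,\theta'\rangle-\langle\theta,\theta'\rangle$ is killed by $\kappa$, by $\delta_{v_N}$ and by every $w_\alpha$. By (6), it equals $\iota r-\iota r'$ plus sectors. Adding such germs removes all the rays.

Now each type occurs equally often as the initial and as the terminal type of a sector. Rays of equal type are $\Gamma_N$-equivalent. So after moving the sectors individually by $\widetilde\Gamma_N$, we can concatenate them into sectors $\langle\theta_i,\gamma_i\theta_i\rangle$. With $\gamma=\prod\gamma_i$,
$$\kappa(c_N)\in h(\gamma)+\mathbb Z\,\mathrm{pt}_N,\qquad d(\gamma)=\Delta_N(f).$$
Lemma 7 gives $[f]\in\mathcal E$, and Lemma 6 gives $[f]=0$. ∎

It remains to turn an equality in $\mathcal K$ into an actual equidecomposition. We use the method of [LTT, §§3–4], and include the planar proof for completeness. A *polyhedral set* here is a finite union of relatively open rational simplices.

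**Proposition 10.** *Let $X,Y\subset\mathbb R^2$ be polyhedral sets that both contain a closed rational triangle $W$ with edge $[0,e_1]$. If $[X]=[Y]$ in $\mathcal K$, then $X$ and $Y$ are rationally equidecomposable.*

*Proof.* The group $\mathcal K$ is the group completion of the monoid of rational equidecomposability classes. So there are a polyhedral set $R$ and a piecewise-$G$ bijection
$$\Phi:(X\setminus W)\sqcup R\to(Y\setminus W)\sqcup R.$$

*Step 1: shrinking $R$.* Fixed points of $\Phi$ can be deleted from $R$. So can any polyhedral $Z\subset R$ with $\Phi(Z)\cap Z=\varnothing$, by using $\Phi^2$ on $\Phi^{-1}(Z)$.

Delete the fixed points. Then take a dyadic grid so fine that the points $x\in R$ sharing a cell with $\Phi(x)$ make up at most half the area of $R$. Let $V$ be the part of $R$ in a uniformly random union of cells. The set $Z=V\setminus\Phi^{-1}(V)$ can be deleted, and its expected area is at least $\operatorname{area}(R)/8$. By repeating this, we make the area of $R$ as small as we wish.

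*Step 2: embedding most of $R$ in $W$.* Fix a closed rational square $B\subset\operatorname{int}W$. By Step 1, we can cover $R$ by small grid squares $C$ and assign to each two open squares $J_1,J_2\subset B$ of twice its side, with all the assigned squares disjoint. Choose independent rational vectors $a_1,a_2$ with $C+a_i\subset J_i$.

Use unimodular coordinates in which $a_1$ is horizontal. There is an open interval $I$ with $C+(s,0)\subset J_1$ for $s\in I$. The group $\mathbb Z+\mathbb Zy$ meets $I$ unless $y$ is rational with bounded denominator. When it does meet $I$, a map $(x,y)\mapsto(x+i+jy,y)$ in $G$ sends the slice of $C$ at $y$, and all nearby slices, into $J_1$. By compactness, $C$ embeds piecewise in $J_1$, except for arbitrarily thin neighbourhoods of finitely many rational lines parallel to $a_1$.

Treat the remainder in the same way with $a_2$ and $J_2$. What is then left of $R$ lies in arbitrarily small neighbourhoods of a fixed finite set $R_0$ of rational points.

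*Step 3: the remaining neighbourhoods.* Move each point of $R_0$, say of denominator $m$, to $(1/m,0)$. At that point $W\setminus B$ contains a small sector, which we split into as many subsectors as needed.

If a rational line $\ell$ meets a pointed cone only in its apex, powers of $s_\ell$ squeeze the cone towards either ray of $\ell$. Two such moves put any quadrant inside any prescribed subsector. So sufficiently small punctured neighbourhoods of the points of $R_0$ embed disjointly in $W\setminus B$.

Thus $R\setminus R_0$ embeds in $W$. Adding the unused part of $W$ to both sides of $\Phi$ gives a piecewise-$G$ bijection $X\sqcup R_1\to Y\sqcup R_1$, with $R_1=R\cap R_0$ finite. The deletions of Step 1 remove the points of $R_1$ one at a time. ∎

### Proof of Theorems B(1) and C

Necessity in Theorem C follows from Section 2.2 and the invariance of $L$.

Let $P$ be a pseudo-integral polygon with lattice perimeter $b$. Pick's formula at multiples of the denominator gives
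$$L_P(t)=\operatorname{area}(P)t^2+\tfrac b2t+1.$$
By reciprocity, $t\,\partial P$ contains exactly $bt$ lattice points. An edge not on a lattice line would contribute none for $t\equiv1$ modulo the denominator, which is impossible for large $t$. Hence $1_P\in\mathcal F'$.

Also $L_P(1)>1$, so $P$ contains a primitive lattice segment. After applying an element of $G$, we may assume that $P$ contains $W=\operatorname{conv}\{0,e_1,(\frac12,\eta)\}$ for all small rational $\eta>0$.

Integral polygons have unimodular triangulations. So the image of $\mathcal F_{\mathbb Z}$ in $\mathcal K$ is generated by the open unimodular simplices of dimensions $0,1,2$. Their Ehrhart polynomials $1$, $t-1$ and $\binom{t-1}2$ are independent, so $L$ is injective on this image.

Suppose $P$ and $Q$ have the same Ehrhart polynomial and the same invariants $\Delta_N$. Proposition 9, applied to $1_P-1_Q$, then gives $[P]=[Q]$ in $\mathcal K$. By Proposition 10, they are rationally equidecomposable.

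Finally, suppose that $\Delta_N(P)=0$ for all $N\notin\mathcal N$. This is automatic under the hypothesis of Theorem B(1). Write
$$L_P(t)=f_0+f_1(t-1)+f_2\tbinom{t-1}2,\qquad f_i\in\mathbb Z.$$
Here $f_0=L_P(1)\ge2$ and $f_2=2\operatorname{area}(P)\ge1$. Also $f_1=L_P(2)-L_P(1)\ge1$, since $f_1$ counts the points of $P$ of denominator $2$.

Let $Y$ be a disjoint union of $f_i$ open unimodular $i$-simplices, for $i=0,1,2$. Choose it to include $0$, $e_1$, the open segment between them, and the interior of $\operatorname{conv}\{0,e_1,e_2\}$. Then $Y\supset W$. Proposition 9 gives $[P]=[Y]$ in $\mathcal K$, and Proposition 10 shows that $P$ and $Y$ are rationally equidecomposable. ∎

## References

* [BR] M. Beck and S. Robins, *Computing the Continuous Discretely*, 2nd ed., Springer, 2015.
* [Da] H. Davenport, On some infinite series involving arithmetical functions, I and II, *Quart. J. Math. Oxford* 8 (1937), 8–13 and 313–320.
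* [DS] F. Diamond and J. Shurman, *A First Course in Modular Forms*, Springer, 2005.
* [EHS] J. Erbe, C. Haase and F. Santos, Ehrhart-equivalent 3-polytopes are equidecomposable, arXiv:1807.09485.
* [FPRR] C. G. Fernandes, J. C. de Pina, J. L. Ramírez Alfonsín and S. Robins, On the period collapse of a family of Ehrhart quasi-polynomials, arXiv:2104.11025.
* [Gr] P. Greenberg, Piecewise $SL_2\mathbb Z$ geometry, *Trans. Amer. Math. Soc.* 335 (1993).
* [HM] C. Haase and T. B. McAllister, Quasi-period collapse and $GL_n(\mathbb Z)$-scissors congruence in rational polytopes, *Contemp. Math.* 452 (2008); arXiv:0709.4070.
* [KPT] M. Kontsevich, V. Pestun and Yu. Tschinkel, Equivariant birational geometry and modular symbols, *J. Eur. Math. Soc.* 25 (2023).
* [KW] A. M. Kasprzyk and B. Wormleighton, Quasi-period collapse for duals to Fano polygons: an explanation arising from algebraic geometry, arXiv:1810.12472.
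* [LTT] F. Liu, J. Tang and S. Tao, Ehrhart-equivalent lattice polytopes are $GL_d(\mathbb Z)$-equidecomposable, arXiv:2612.05174.
* [Ma] Yu. I. Manin, Parabolic points and zeta functions of modular curves, *Izv. Akad. Nauk SSSR Ser. Mat.* 36 (1972), 19–66.
* [MW] T. B. McAllister and K. M. Woods, The minimum period of the Ehrhart quasi-polynomial of a rational polytope, *J. Combin. Theory Ser. A* 109 (2005).
* [RS] M. H. Ring and A. Schürmann, Local formulas for Ehrhart coefficients from lattice tiles, arXiv:1709.10390.
* [TW1] P. Turner and Y. Wu, Discrete equidecomposability and Ehrhart theory of polygons, *Discrete Comput. Geom.* 65, 90–115; arXiv:1412.0196.
* [TW2] P. Turner and Y. Wu, Conditions for discrete equidecomposability of polygons, arXiv:1412.0191.
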